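\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\A{\mathcal{A}}\def\F{\mathcal{F}}\def\D{\mathcal{D}}\def\T{\mathcal{T}}
\def\1{\mathbf{1}}\def\e{\mathbf{e}}\def\eps{\varepsilon}\def\ls{\lesssim}
\def\st{\mathrm{start}}\def\en{\mathrm{end}}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Var}{Var}

\title{Infinite measure universal sets in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a convergent sequence of distinct points in the plane which has an invertible affine image inside every planar set of positive Lebesgue measure. More generally, we show that the affine form of the Erd\H{o}s similarity conjecture is false in every dimension $d\geq 2$.

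On the line, the same argument gives null sequences $(a_n)$ and $(b_n)$ such that every set of positive measure contains $\{x+ta_n+ub_n: n\geq1\}$ for some $x$ and some $t,u>0$. The original conjecture, which has only one dilation parameter, remains open.
\end{abstract}

\section{Introduction}

A set of positive Lebesgue measure almost fills some small cube, and so contains a shrunken copy of any finite configuration. This observation goes back to Steinhaus \cite{St}. Erd\H{o}s \cite{Er} conjectured that no infinite subset of the line has the same property. The history of this problem, now called the Erd\H{o}s similarity conjecture, is surveyed in \cite{JLM}.

The heuristic behind the conjecture is simple. If we place a configuration at random, then each of its points misses the target set with some small probability. With infinitely many points, one of them should miss. The difficulty is that the conjecture concerns every placement, including very atypical ones.

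In this article we show that, in the plane, a suitable atypical placement can always be found. We steer an affine map, scale by scale, so that all terms of a rapidly converging sequence stay inside the target.

Our results are stated in Section \ref{results} and compared with earlier work in Sections \ref{line} and \ref{methods}. Section \ref{outline} outlines the proofs, which occupy Sections \ref{stepsec}--\ref{finalsec}.

\medskip\noindent\textbf{Notation.} Lebesgue measure is $|\cdot|$, the $\ell^1$ norm of a vector is $\|\cdot\|$, and $\e_n$ is the $n$th unit vector. Distances between measures are in total variation. We write $X\ls Y$ for $X\leq CY$. In Sections \ref{stepsec} and \ref{gamesec} the constant $C$ is absolute, and in particular does not depend on the number of points.

\subsection{Measure universal sets}\label{results}

We use the definition of Gallagher, Lai and Weber \cite{GLW}.

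\begin{defn}
A set $A\subseteq\R^d$ is measure universal if every measurable $E\subseteq\R^d$ with $|E|>0$ contains $x+MA$, for some $x\in\R^d$ and some invertible linear map $M$.
\end{defn}

The conjecture that no infinite subset of $\R^d$ is measure universal appears in \cite{GLW}, and in the work of Li, Wang and Xu \cite{LWX}.

\begin{theorem}\label{main}
For every $d\geq2$ there is an infinite compact measure universal subset of $\R^d$.
\end{theorem}

This is a consequence of the following result.

\begin{theorem}\label{param}
Let $d\geq1$, let $\mathcal U\subseteq\R^d\times\R^d$ be a closed cube of side one, and let $\theta_1,\theta_2,\ldots\in[1,2]$ be algebraically independent. There exist $\eps>0$ and $r_n\downarrow0$ with the following property. For every compact $E\subseteq[0,1]^d$ with $|E|>1-\eps$, there are $x\in\R^d$ and $(u_1,u_2)\in\mathcal U$ such that
\[x+r_n(u_1+\theta_nu_2)\in E\qquad\text{for all }n\geq1.\]
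\end{theorem}

\begin{cor}\label{linecor}
There are positive null sequences $(a_n),(b_n)$ such that every $E\subseteq\R$ of positive measure contains $\{x+ta_n+ub_n:n\geq1\}$ for some $x\in\R$ and $t,u>0$.
\end{cor}

The rate of decay of $(r_n)$ comes from a compactness argument and is not explicit.

\subsection{Comparison to the problem on the line}\label{line}

The known results on the line all support the conjecture. Falconer \cite{Fa} and Eigen \cite{Ei} proved it for sequences with $a_{n+1}/a_n\to1$, and Bourgain \cite{Bo} for sums of three infinite sets. Kolountzakis \cite{Ko} showed that almost every dilation of any infinite set can be avoided. Recently the conjecture has been proved for geometric sequences \cite{OA} (see also \cite{IY}), for sequences whose consecutive ratios are bounded below \cite{JX}, and for uncountable sets \cite{Un}. In higher dimensions, \cite{LWX} extends the theorem of Falconer and Eigen.

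In the other direction, Feng, Lai and Xiong \cite{FLX} embed every lacunary sequence in every set of positive measure by a bi-Lipschitz map. Such a map can place each point separately, whereas we have only finitely many parameters. We know of no earlier example in the literature of an infinite measure universal set, in any dimension.

Our proof needs both $u_1$ and $u_2$. It does not settle the case $d=1$, nor the planar problem in which $M$ must be a similarity.

\subsection{Connections to other methods}\label{methods}

Bourgain \cite{Bo} reformulated the problem on tori. We also pass to a compact model, but ours is a nilmanifold. We obtain it from the inverse theorem of Green, Tao and Ziegler \cite{GTZ} and the equidistribution theorem of Green and Tao \cite{GT}, in the manner of their arithmetic regularity lemma \cite{GTreg}.

The steering uses a potential function, as in Erd\H{o}s and Selfridge \cite{ES}. It also uses an inequality of Rosenthal's type \cite{Ro}, proved by a martingale analogue of the Littlewood--Paley theory for lacunary directions \cite{NSW}. Lemma \ref{marg} is dual to an estimate which is classical for independent variables \cite{JS}.

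\subsection{Outline of the proofs}\label{outline}

Write $v=(x,u_1,u_2)$, $y_n=u_1+\theta_nu_2$ and $z_n=x+r_ny_n$. At very fine scales, the points $z_1,\ldots,z_k$ see $E$ through a nilmanifold. Algebraic independence lets us reveal this nilmanifold in steps indexed by $s\in\Z^k$. At step $s$, the point $z_n$ learns its own `digit' number $s+\e_n$, and the new digits of different points are pairwise independent. So we can bias one point away from the complement of $E$ without changing the law of any other single point.

Trouble arises when two points need a bias at the same step. The differences $\e_n-\e_m$ are distinct, so under Lebesgue measure the expected number of such collisions is small, uniformly in $k$. However, a bias can correlate the digits of two other points, and so make later collisions more likely.

We therefore track a slightly concave function of the predicted number of collisions, and count a change in a point's predictions as an activity that can itself collide. Concavity then pays for the correlations. Section \ref{stepsec} proves this for one step, and Section \ref{gamesec} iterates it. Section \ref{nilsec} constructs the steps. Section \ref{finalsec} introduces the points one at a time and completes the proofs.

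\section{A single step}\label{stepsec}

\begin{defn}
A step is a probability space with pairwise independent $\sigma$-fields $\A_0,\ldots,\A_k$ such that, for all bounded, centred, $\A_n$-measurable $\phi_n$,
\begin{equation}\label{ros}
\E\Big(\sum\phi_n\Big)^4\ls\Big(\sum\E\phi_n^2\Big)^2+\sum\E\phi_n^4.
\end{equation}
\end{defn}

Pairwise independence gives Bessel's inequality $\sum_n\Var\E[Y|\A_n]\leq\E Y^2$.

\begin{lemma}\label{marg}
Let $g_n$ be centred and $\A_n$-measurable, with $|g_n|\leq1$ and $\sum\E g_n^2\leq1$. There is $G$ with $|G|\ls1$ and $\E[G|\A_n]=g_n$ for all $n$.
\end{lemma}
\begin{proof}
Let $G_1$ be $\sum g_n$ truncated at $\pm M$, where $M$ is a large constant. By \eqref{ros}, $\|G_1-\sum g_n\|_2\ls1/M$. So $f_n=g_n-\E[G_1|\A_n]+\E G_1$ satisfies $|f_n|\leq3M$ and $\sum\E f_n^2\ls M^{-2}$.

The events $F_n=\{|f_n|>1/4\}$ have total probability $O(M^{-2})$. Let $G_2=f_n$ where $F_n$ is the only one of them to occur, and $G_2=0$ elsewhere. Then $\E[G_2|\A_n]=f_n\1_{F_n}+O(1/M)$ and $\|G_2\|_2\ls1/M$. Thus $G_1+G_2$, once centred, solves the problem up to errors $g_n'$ with $|g_n'|\leq1/2$ and $\sum\E g_n'^2\leq1/4$. Iterate and sum.
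\end{proof}

Set $\gamma=1/2000$. For the rest of this section we are given $\A_n$-measurable probability densities $\rho_n=1+h_n$, with $\rho_0=1$. Put
\[\alpha_n=\E(h_n^2+h_n^8),\qquad C_n=\{|h_n|\leq1/2\}.\]
For $s$ in a finite set, we are also given constants $Z_n(s)\geq0$ and $\A_n$-measurable variables $Z_n'(s),j_n(s)\geq0$. Suppressing $s$, we assume that
\begin{gather}
\E[\rho_n(Z_n'+j_n)]\leq2Z_n,\label{H1}\\
(Z_n'-Z_n)^2\ls(1+Z_n)j_n,\qquad \min(1,Z_n+Z_n')^\gamma(Z_n'-Z_n)^2\ls(Z_n+Z_n')j_n.\label{H2}
\end{gather}
Define
\[J_n=\E[\rho_nj_n],\qquad\Pi=\sum_{n\neq m}Z_nZ_m,\qquad\Gamma=\sum_{n\neq m}Z_nJ_m.\]
A bar denotes summation over $s$, as in $\bar J_n=\sum_sJ_n(s)$.

\subsection{Small biases}

\begin{lemma}\label{small}
Let $0<\nu\leq\sigma$. Suppose that $\sum_{n\geq2}(\alpha_n+\bar J_n)\ls\nu$, that $\alpha_1\ls\sigma$ and $\bar J_1\ls\nu^{-2}$, and that $\rho_n\ls1/\sigma$ for all $n$. If $\sigma$ is small enough, there is a density $D\ls\max_n\|\rho_n\|_\infty^2$ with $\E[D|\A_n]=\rho_n$ for all $n$, and
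\[\sum_s\sum_{n\neq m}\Cov_D(Z_n',Z_m')\ls\sigma^{1/20}\big(\bar\Gamma+\bar J_0+\nu\sigma+\nu\min(\bar J_1,1)\big).\]
\end{lemma}

\begin{proof}
\textsc{Part 1: the density.} Let $\lambda=\nu^{3/5}$ and $\delta=\nu^{1/5}$. For $n\geq2$ let $B_n=\{|h_n|>\nu^{1/4}\}$, and set $\zeta_n=\infty$ on $B_n$ and $\zeta_n=\bar j_n$ elsewhere. Define
\[\T=\Big\{\sum_{n\geq2,\,n\neq l}\zeta_n>\lambda\text{ for every }l\geq2\Big\},\qquad D_0=\1_{\T^c}\,\rho_1\Big(1+\sum_{n\geq2}h_n\1_{B_n}\Big).\]
Off $\T$ at most one $B_n$ occurs, so $D_0\geq0$. Let $H_n$ be the maximum of $|h_l|\1_{B_l}$ over $l\geq2$, $l\neq n$. Define $H_{nm}$ in the same way, omitting both $n$ and $m$. All the $\rho_n$ are bounded in $L^8$. By pairwise independence and Markov's inequality, for every $n$,
\begin{equation}\label{fib}
\P[\T|\A_n]\ls\nu^{2/5},\qquad\E[H_n^p|\A_n]\ls\nu\quad(2\leq p\leq8).
\end{equation}
Let $t_{nm}=H_{nm}$ if $1\in\{n,m\}$, and $t_{nm}=|h_1|+\rho_1H_{nm}$ otherwise. For $n\neq m$,
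\begin{equation}\label{near}
|D_0-\rho_n\rho_m|\ls\rho_n\rho_m(\delta+t_{nm})\quad\text{off }\T.
\end{equation}

We now correct the marginals. Consider families $g=(g_n)$ of $\A_n$-measurable functions for which $\E[\rho_ng_n]$ does not depend on $n$, with norm
\[\max\Big\{\sup_n\|g_n\|_{L^\infty(\rho_n)},\ \Big(\sum_n\Var_{\rho_n}g_n\Big)^{1/2}\Big\}.\]
Let $(\mathsf TG)_n=\E[D_0G|\A_n]/\rho_n$. We claim that $\mathsf T1-1$ has norm $O(\delta)$. The uniform bound follows from \eqref{fib} and \eqref{near}. It also controls the contribution of the sets $C_n^c$ to the variances, since $\sum\E[\rho_n\1_{C_n^c}]\ls\sigma$. On $C_n$, for $n\neq1$, use
\[\rho_n\big((\mathsf T1)_n-\E D_0\big)=\E[D_0-\rho_1|\A_n]-\E[D_0-\rho_1]-h_n\E D_0,\]
together with Bessel's inequality and $\|D_0-\rho_1\|_2\ls\delta$. This proves the claim.

Next let $g$ have norm $O(1)$ and common mean zero. Put $f_n=\rho_ng_n\1_{C_n}$, so that $|\E f_n|\ls\alpha_n$. Lemma \ref{marg} gives a bounded $G^0$ with $\E[G^0|\A_n]=f_n-\E f_n$. Let $\Omega_0=\T^c\cap\bigcap C_n$, on which $D_0\geq1/4$. Define
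\[G=\1_{\Omega_0}\,G^0/D_0+\1_{\T^c}\sum_ng_n\1_{C_n^c}.\]
The sum has at most two non-zero terms, so $|G|\ls1$.

The function $Y=D_0G-G^0$ vanishes on $\Omega_0$ and is $O(1+D_0)$. On $C_n$ we have $\P[\Omega_0^c|\A_n]\ls\sigma^{2/5}$. By H\"older's inequality, as $\sigma\to0$, $\|Y\|_2=o(1)$ and $\E[Y|\A_n]=o(1)$ uniformly on $C_n$. In the same way $(\mathsf TG)_n=g_n+o(1)$ uniformly off $C_n$. The family $g-\mathsf TG$ has mean $-\E Y$, and on $C_n$
\[\rho_n\big(g_n-(\mathsf TG)_n+\E Y\big)=\E f_n-\E[Y|\A_n]+\E Y+h_n\E Y.\]
By Bessel's inequality, $g-\mathsf TG$ has norm $o(1)$. A non-zero common mean is handled by adding a constant to $G$.

Iterating, $\mathsf TG=g$ can always be solved with $\|G\|_\infty$ at most a constant times the norm of $g$. Apply this to $g=1-\mathsf T1$ and set $D=D_0(1+G)$. Then $D$ has the required marginals, vanishes on $\T$, and satisfies \eqref{near}.

\textsc{Part 2: very small increments.} We treat the pairs $\{n,m\}$ in two groups. For pairs containing $1$ set $\tau=\nu$, and for the others set $\tau=\sigma$. Within a group, write $Z_n'-Z_n=a_n+b_n$, where $a_n$ is the part on $\{Z_n+Z_n'\leq\tau^{20}\}$.

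If $\phi_n$ is $\A_n$-measurable and $\E[\rho_n\phi_n]=0$, then
\begin{equation}\label{L2}
\E\Big[D\Big(\sum\phi_n\Big)^2\Big]\ls\sigma^{-2}\sum\E[\rho_n\phi_n^2].
\end{equation}
Indeed, at most two of the $\phi_n\1_{C_n^c}$ are non-zero where $D>0$. The $\phi_n\1_{C_n}$ are pairwise independent under $\P$, their means are $O((\alpha_n\E[\rho_n\phi_n^2])^{1/2})$, and $D\ls\sigma^{-2}$.

Fix $s$. Let $Q$ and $J$ be the sums of $Z_n$ and $J_n$ over the indices occurring in the group. Let $J^0$ be the part of $J$ with $Z_n\leq\tau^{20}$, so that $(1+Q)J^0\leq2J+\Gamma$. By \eqref{H2},
\[\sum\E[\rho_na_n^2]\ls\tau^{19}J^0,\qquad\sum\E[\rho_n(a_n^2+b_n^2)]\ls(1+Q)J.\]
By \eqref{L2} and Cauchy--Schwarz, the covariances involving some $a_n$ total $O(\tau^7(J+\Gamma))$. After summing over $s$ this is acceptable in both groups, because $\bar J_1\ls\nu^{-2}$.

\textsc{Part 3: the other increments.} It remains to bound the sum of $\E[(D-\rho_n\rho_m)b_nb_m]$. Put $\kappa=\tau^{-1/100}$ and $b_n^*=b_n\1\{Z_n'>2Z_n\}$. By \eqref{H2}, $b_n^2\ls\kappa(Z_n+Z_n')j_n$. Hence
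\begin{gather*}
b_n^-\ls\sqrt{\kappa Z_nj_n},\qquad b_n^*\ls\kappa j_n,\qquad\E[\rho_n|b_n|]\ls\sqrt{\kappa Z_nJ_n},\\
|b_nb_m|\ls\kappa(Z_nj_m+Z_mj_n)+b_n^*b_m^*.
\end{gather*}
On $\T$ only the negative part of $b_nb_m$ matters. By \eqref{fib}, $\E[\rho_n\1_\T b_n^-|\A_m]\ls\nu^{1/10}\sqrt{\kappa Z_nJ_n}$. So $\T$ contributes at most $O(\nu^{1/10}\kappa\bar\Gamma)$.

Off $\T$ we use \eqref{near}. The term $\delta$ contributes $O(\delta\kappa\bar\Gamma)$. H\"older's inequality gives $\E[\rho_nt_{nm}|\A_m]\ls\tau^{1/2}$, so the terms $\kappa Z_nj_m$ contribute $O(\tau^{1/2}\kappa\bar\Gamma)$. We are left with the sum of
\[\E[\1_{\T^c}\,\rho_n\rho_mt_{nm}b_n^*b_m^*].\]
Off $\T$ there is a random $l\geq2$ with $\sum_{n\geq2,n\neq l}\rho_n\bar j_n\leq2\lambda$, and if some $B_n$ occurs then $l=n$.

\emph{Pairs with $n,m\geq2$.} One member of each pair differs from $l$. So the total is
\[\ls\kappa^2\lambda\sum_{m\geq2}\E[\rho_m\bar j_m(|h_1|+\rho_1H_m)]\ls\kappa^2\lambda\sigma^{1/2}\nu\ls\sigma^{1.08}\nu.\]

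\emph{Pairs $\{1,m\}$.} If $m\geq2$ and $t_{1m}\neq0$, then $m\neq l$. So the pairs with $m\geq2$ give $O(\kappa^2\lambda\E[\rho_1\bar j_1H_1])=O(\nu^{1.08}\bar J_1)$. We use this when $\bar J_1\leq1$. For any $m\neq1$, Cauchy--Schwarz also gives
\[\E[\rho_1t_{1m}b_1^*|\A_m]\ls\nu^{1/4}\sqrt{(1+Z_1)J_1}\ls\nu^{1/4}(1+Z_1).\]
So the pair contributes $O(\nu^{0.24}\sum_s(1+Z_1)J_m)$. We use this when $m=0$ or $\bar J_1>1$.

\emph{Pairs $\{0,n\}$ with $n\geq2$.} Here $t_{0n}\leq|h_1|+\rho_1H_0$, whose $L^4$ norm given $\A_0$ is $O(\sigma^{1/8})$. Off $\T$,
\[\sum_{n\geq2}\rho_nb_n^*\ls\kappa\lambda+(1+H_0)^{1/2}\Big(\sum_{n\geq2}\rho_nb_n^2\Big)^{1/2}.\]
By H\"older's inequality, $\E[\1_{\T^c}\sum_{n\geq2}\rho_nt_{0n}b_n^*|\A_0]\ls\sigma^{1/8}(1+\sum_{n\geq2}Z_n)$. The total is $O(\kappa\sigma^{1/8}(\bar J_0+\bar\Gamma))$, which completes the proof.
\end{proof}

\subsection{One large bias}

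When $\rho_1$ is far from $1$ we use it alone, and record the other biases as weights.

\begin{lemma}\label{large}
Suppose that $\rho_1\leq M$, $\bar\Pi\leq1$ and $Z_0\leq2$. Let $Z_1''=Z_1'$, and $Z_n''=\rho_n\1_{C_n}Z_n'$ for $n\neq1$. With $\nu=\sum_{n\geq2}\big(\bar J_n+\alpha_n(1+\bar Z_n)^\gamma\big)$,
\[\sum_s\sum_{n\neq m}\Cov_{\rho_1}(Z_n'',Z_m'')\leq\bar\Gamma+\bar J_0+O(M^2\nu).\]
\end{lemma}
\begin{proof}
Pairs containing $1$ contribute nothing, so we may assume $k\geq2$. For $n\neq1$ write $X_n=Z_n''-\E Z_n''=a_n+b_nZ_n$, where $a_n$ and $b_n$ are the centred versions of $\rho_n\1_{C_n}(Z_n'-Z_n)$ and $\rho_n\1_{C_n}$. Then $\E a_n^2\ls(1+Z_n)J_n$ and $\E b_n^2\ls\alpha_n$. It suffices to bound $M\,\E|\sum_{n\neq m}X_nX_m|$, with the index $1$ omitted.

Fix $s$ and let $o\geq2$ maximise $Z_o$. Let $S$ and $J$ be the sums of $X_n$ and $J_n$ over $n\geq2$, $n\neq o$. Let $q=\sum_{n\neq1,o}Z_n$. Then $q\leq3$ and $Z_oq\leq\Pi$, and
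\[\E S^2\ls J+\nu\Pi,\qquad(1+Z_o)\E(S+X_0)^2\ls J+J_0+\Gamma+\nu\Pi.\]
The pairs avoiding $o$ contribute at most
\[2M(\E S^2+\|X_0\|_2\|S\|_2)\leq J_0/2+O(M^2(J+\nu\Pi)).\]
Similarly,
\[2M\,\E|a_o(S+X_0)|\leq(\Gamma+J_0)/2+O(J+\nu\Pi+M^2J_o).\]
The products $b_oZ_ob_nZ_n$ contribute $O(M\nu\Pi)$.

For the products $b_oZ_oa_n$, split $a_n$ according to whether $Z_n'\leq2q$, and centre each part. By \eqref{H2}, the first parts have total variance $O(q^{1-\gamma}(J+J_0))$. The second parts have total $L^1$ norm $O(\min\{q,q^{-\gamma}(J+J_0)\})$. By pairwise independence the contribution is
\[O\Big(MZ_o\sqrt{\alpha_oq^{1-\gamma}(J+J_0)}\Big)\leq\Gamma/2+O(M^2\alpha_oZ_oq^{1-\gamma}).\]
Finally, by H\"older's inequality, the sum of $Z_oq^{1-\gamma}$ over those $s$ with $o=n$ is at most $\bar Z_n^\gamma\bar\Pi^{1-\gamma}$.
\end{proof}

\section{Steering finitely many points}\label{gamesec}

\subsection{Towers and joinings}

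Order $\Z^k$ lexicographically. A \emph{finite filtration} is an increasing family of $\sigma$-fields $\F_{s-}\subseteq\F_s$, $s\in\Z^k$, which changes only at finitely many $s$, called its jumps. Its first and last members are $\F_{-\infty}$ and $\F_\infty$.

A \emph{tower} is a standard probability space $X$ with a finite filtration $(\mathcal X_s)$ whose first member is trivial. Its \emph{moves} are its jumps, followed by a last move from $\mathcal X_\infty$ to the full $\sigma$-field.

\begin{defn}
A joining of towers $X_1,\ldots,X_k$ is a standard probability space $\Omega$, with measure preserving maps $\pi_n:\Omega\to X_n$, a finite filtration $(\F_s)$ and $\sigma$-fields $\A_0,\ldots,\A_k$, such that:
\begin{itemize}
\item[(J1)] $\pi_n$ is $\A_n$-measurable and $\E[\phi\circ\pi_n|\F_s]=\E[\phi|\mathcal X_{s+\e_n}]\circ\pi_n$, and likewise at $s-$.
\item[(J2)] Conditional expectations on $\A_n$ and on $\F_s$ commute.
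\item[(J3)] Given $\F_{s-}$, the $\sigma$-fields $\A_n\cap\F_s$ form a step.
\item[(J4)] $\A_0\subseteq\F_\infty$, and the $\A_n$ are independent given $\F_\infty$.
\end{itemize}
\end{defn}

A \emph{label} is a pair $(i,s)$ with $i\geq1$ and $s\in\Z^i$. We call $i$ its stage, and for $n\leq i$ we let $\e_n$ act by translating $s$. All vectors indexed by labels are non-negative and finitely supported.

Our concave function is
\[\psi(p)=p(1+p^\gamma)^{-1/(2\gamma)}.\]
Differentiation gives $0<\psi'\leq1$, $\psi(p)\asymp\min(p,\sqrt p)$ and $-\psi''(p)\asymp\min(1,p)^\gamma\psi(p)/p^2$. For $R\in[1/2,2]$, the quantities
\begin{equation}\label{breg}
Z=R\psi(p),\qquad Z'=R\psi(p'),\qquad j=R\big(\psi(p)+\psi'(p)(p'-p)-\psi(p')\big)
\end{equation}
satisfy \eqref{H2}. The second inequality there follows from Taylor's formula, keeping only the part of the integral above $\max(p,p')/2$. It implies the first when $p'\leq4t$, where $t=\max(p,1)$. Otherwise, the part of the integral over $[t,2t]$ gives $j\gtrsim p'/\sqrt t$, which suffices.

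\subsection{One point}\label{onepoint}

Let a tower be given, with a function $\Phi_\en:X\to[0,1]$ of positive mean and a bounded random vector $p_\en$ indexed by labels of stages greater than $k$. Let $\Phi$ be the martingale of conditional expectations of $\Phi_\en$. Let $\Lambda\geq1$ be a constant, to be fixed in Proposition \ref{game}.

For a move from $\Phi>0$ to $\Phi'$, with expectations conditional on the past, define
\[\xi=\frac{\Phi'}{\Phi}-1,\qquad\rho=\frac{(1+500\xi)_+}{\E(1+500\xi)_+},\qquad a=\Lambda\Phi^{-20}\,\E(\rho-1)^2.\]
Then $\rho\leq500/\Phi$, and $\Phi'\geq\Phi/2$ wherever $\rho>0$.

\begin{lemma}\label{lyap}
For an absolute constant $C_1$, the function $U(\Phi)=C_1\Lambda^2(\Phi^{-50}-1)$ satisfies $\E[\rho U(\Phi')]+2(a+a^2)\leq U(\Phi)$.
\end{lemma}
\begin{proof}
For $\xi>-1/500$ we have $(1+\xi)^{-50}\leq(1+50\xi)^{-1}$. It follows that, for all $\xi\geq-1$,
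\[(1+500\xi)_+\big((1+\xi)^{-50}-1\big)\leq-50\xi-\min(\xi^2,|\xi|).\]
With $m=\E\min(\xi^2,|\xi|)$ we get $\E[\rho\Phi'^{-50}]\leq\Phi^{-50}(1-m/501)$. Also $\E(\rho-1)^2\ls m/\Phi$ and $m\leq2$. So $a+a^2\ls\Lambda^2\Phi^{-42}m$.
\end{proof}

Let $W$ be the product of the $\rho$ over all moves, and let $\E^*$ denote expectation with density $W$. Note that $W=0$ where $\Phi_\en=0$.

Working backwards, we attach an \emph{activity} $w$ to each jump $s$. It is known before the jump, and is stored under the new label $(k,s)$. At any time, the \emph{prediction} $p$ is the conditional $\E^*$-expectation of the vector consisting of $p_\en$ and the activities of the jumps not yet made. We define
\[w=a+a^2+\frac14\sum_l\big(\psi(p(l))-\E[\rho\,\psi(p'(l))]\big),\]
where $p,p'$ are the predictions before and after the jump, and $l$ runs over the labels that remain after it. The subscript `start' denotes initial values, and $p_\st^{\rm new}$ is the part of $p_\st$ of stage $k$. Put $L(p)=\sum_l(2p(l)-\psi(p(l)))\geq\|p\|$.

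\begin{lemma}\label{one}
Let $\Delta=U(\Phi_\st)-\E^*U(\Phi_\en)$.
\begin{itemize}
\item[(a)] $L(p)-U(\Phi)$ is a submartingale under $\E^*$.
\item[(b)] $\E^*\log W\leq\Delta$, and $\E[\sqrt W e^{-U(\Phi_\en)}]\geq e^{-U(\Phi_\st)}$.
\item[(c)] $\|p_\st^{\rm new}\|\leq\Delta+\frac13\sum_l\big(\psi(p_\st(l))-\E^*\psi(p_\en(l))\big)$, summed over the labels of $p_\en$.
\end{itemize}
\end{lemma}
\begin{proof}
At each move $L(p)\leq\E[\rho L(p')]+2(a+a^2)$, so (a) follows from Lemma \ref{lyap}. Since $\E[\rho\log\rho]\leq a$, the same lemma gives the first part of (b). The second part is Jensen's inequality under $\E^*$. For (c), sum the definition of $w$ over the jumps. The Jensen gaps of each label telescope, and those of the new labels total at most $\|p_\st^{\rm new}\|$.
\end{proof}

\subsection{All the points together}

For weights $R_1,\ldots,R_k$ and vectors $p_0,\ldots,p_k$, set $Z_0(s)=\psi(p_0(s))$ and $Z_n(s)=R_n\psi(p_n(s+\e_n))$, where $s$ now runs over labels. The potential is
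\begin{equation}\label{pot}
\Psi=\sum_{n\geq1}(\sqrt{R_n}-1)^2+\sum_s\sum_{n\neq m}Z_n(s)Z_m(s).
\end{equation}

\begin{prop}\label{game}
There are absolute constants $\beta>0$ and $\Lambda$ for which the following holds. Take a joining of $k$ towers. Suppose that each has at most $T$ jumps, and carries data with $\Phi_\st\geq\eta>0$ and $L(p_\en)\leq U(\Phi_\en)+1$. Let $R_n\in[1/2,2]$. Let $\phi$ be an $\A_0$-measurable vector with entries in $[0,2]$, indexed by labels of stages greater than $k$.

Then there are functions $D\geq0$ and $R_n'\in[1/2,2]$ on $\Omega$, with $D$ bounded in terms of $k,T,\eta$, such that
\begin{gather}
\E[D|\A_0]\leq1,\qquad\E[DR_n'|\A_n]\leq R_n\,W_n\circ\pi_n,\label{gm}\\
\beta(1-\E D)+\E[D\Psi_\en]\leq\Psi_\st+\sum_s\big(\psi(\E\phi(s))-\E\psi(\phi(s))\big).\label{gc}
\end{gather}
Here $\Psi_\st$ uses $R$, the initial predictions and $p_0=\E\phi$, while $\Psi_\en$ uses $R'$, the final predictions and $p_0=\phi$.
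\end{prop}

\begin{proof}
We follow the filtration $\F$, with $p_0=\E[\phi|\F]$ and
\[\Xi=\sum_s\big(\psi(p_0(s))-\E[\psi(\phi(s))|\F]\big)\geq0.\]
Revealing $\F_{-\infty}$ changes only $p_0$, and does not increase $\Psi+\Xi$ in the mean. We stop, setting $D=0$, as soon as $\Psi+\Xi\geq\beta$. Until then all weights lie in $[1/2,2]$.

At each jump we will choose a conditional density with marginals $\tilde\rho_n$, where $\tilde\rho_0=1$, and new weights with $\tilde\rho_nR_n'\leq\rho_nR_n$. Then \eqref{gm} follows from (J1) and (J2) by backward induction. We use the notation of Section \ref{stepsec} and \eqref{breg} for the labels that remain after the jump. Since $\Xi$ falls by $\bar J_0$ in the mean, \eqref{gc} follows if $\Psi$ rises by at most $\bar J_0$ in the mean. In the last move we simply use $\prod\rho_n$, which does not increase $\Psi$ in the mean, by (J4) and concavity.

Consider a jump. Renumber the points $1,\ldots,k$ so that $w_1$ is the largest activity, and put $\omega=\sum_{n\geq2}w_n$. A tower that does not jump has $w_n=0$ and $\rho_n=1$. The current label leaves the potential, which releases
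\[\mathcal R=\sum_{n\neq m;\ n,m\geq1}R_nR_m\psi(w_n)\psi(w_m)\leq\beta.\]
As $w_1$ is largest, $\omega^2+\psi(w_1)\omega\ls\mathcal R$. Also $\alpha_n\ls\Phi_n^{-6}\E h_n^2$, so $\alpha_n+\bar J_n\ls w_n$. None of these constants depends on $\beta$ or $\Lambda$. We will use the elementary inequality
\begin{equation}\label{gain}
\sum_{n\neq m}(cZ_n-J_n)(cZ_m-J_m)\leq c^2\Pi-\Gamma\qquad(c\geq1,\ 0\leq J_n\leq cZ_n).
\end{equation}
Let $M=500/\Phi_1$.

\textsc{Case 1: $M\alpha_1\leq\beta$.} Put $\nu=\sum_{n\geq2}(\alpha_n+\bar J_n)$ and $\sigma=\nu+\alpha_1\ls\sqrt\beta$. If $\nu=0$, use the density $\rho_1$, for which all covariances vanish. Otherwise
\[\nu\sigma+\nu\min(\bar J_1,1)\ls\mathcal R,\qquad\bar J_1\ls\nu^{-2}.\]
Let $m_n=\E[\rho_n\1\{\rho_n>1/\sigma\}]\ls\sigma^7\alpha_n$. If $m_1\neq0$ then $M>1/\sigma$, so $\alpha_1\leq\beta\sigma$ and $\sigma\leq2\nu$. Hence $\sum m_n\ls\sigma^7\nu$. Set
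\[\tilde\rho_n=\frac{\rho_n\1\{\rho_n\leq1/\sigma\}}{1-m_n},\qquad R_n'=(1-m_n)R_n.\]
Apply Lemma \ref{small} to the $\tilde\rho_n$, and apply \eqref{gain} with $c=1/(1-\max m_n)$, computing $J_n$ and $\Gamma$ from the $\tilde\rho_n$. The mean increase of $\Psi$ is at most
\[-\mathcal R-\bar\Gamma+O\big(\sigma^{1/20}(\bar\Gamma+\bar J_0+\mathcal R)\big).\]
This is at most $\bar J_0$ if $\beta$ is small. We now fix $\beta$.

\textsc{Case 2: $M\alpha_1>\beta$.} Then $\psi(w_1)\gtrsim a_1\gtrsim\Lambda\beta M^2$. Use the density $\rho_1$, keep $R_1$, and set $R_n'=R_n\rho_n\1_{C_n}$ for $n\geq2$. The first sum in \eqref{pot} rises by $O(\sum_{n\geq2}\alpha_n)$ in the mean.

By Lemma \ref{one}(a), $\bar Z_n\ls\Lambda^2\Phi_n^{-50}$. So the quantity $\nu$ in Lemma \ref{large} is $O(\omega)$, uniformly in $\Lambda$. By that lemma and \eqref{gain}, the mean increase of $\Psi$ is at most $\bar J_0-\mathcal R+O(M^2\omega)$. Since $\mathcal R\gtrsim\Lambda\beta M^2\omega$, it suffices to take $\Lambda$ large.

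Finally, at most $kT+1$ of the conditional densities differ from $1$, and $\Phi_n\geq2^{-T}\eta$ before each move. This bounds $D$.
\end{proof}

\section{Existence of joinings}\label{nilsec}

Fix $k$ and algebraically independent positive reals $r_1,\ldots,r_k,\theta_0,\ldots,\theta_k$. Recall that $v=(x,u_1,u_2)$, that $y_n=u_1+\theta_nu_2$ for $0\leq n\leq k$, and that $z_n=x+r_ny_n$ for $1\leq n\leq k$.

\begin{prop}\label{struct}
Let $q\in\mathbb N$, $\delta>0$ and $\chi:\mathbb N\to\{2^{-i}:i\geq1\}$. There is a finite list of pairs $(T,\ell)$, with $\ell\leq\delta$ dyadic, such that for every measurable colouring $c:[0,1)^d\to\{1,\ldots,q\}$ one of the pairs has the following property, where $\chi=\chi(T)$.

For each dyadic cube $I$ of side $\ell$ there is a tower $X_I$ with at most $T$ jumps, whose points are coloured, and for $z\in I$ there is a probability measure $\mathcal K_z$ on $X_I$, such that:
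\begin{itemize}
\item[(S1)] $\int\mathcal K_z\{\text{colour}\neq c(z)\}\,dz\leq\delta$.
\item[(S2)] The average of $\mathcal K_z$ over any cube of side $\chi^2\ell$ in $I$ is within $\chi$ of the law of $X_I$.
\item[(S3)] Let $Q\subseteq[0,1]^d\times\mathcal U$ be a cube of side $\chi^3\ell$ with $z_n(Q)\subseteq I_n$ for $1\leq n\leq k$. There is a joining $\Omega$ of the $X_{I_n}$, and a coupling of $\omega\in\Omega$ with a uniform point $v\in Q$, such that the law of $(v,\pi_n\omega)$ is within $\chi$ of $dv\,\mathcal K_{z_n(v)}/|Q|$. Further, if $0\leq n\leq k$ and $\phi$ is any function of $(x,y_n)$ with $|\phi|\leq1$, then $\E[\phi|\omega]$ is within $\chi$ in $L^1$ of its conditional expectation on $\A_n$.
\end{itemize}
\end{prop}

If the proposition fails, there is a sequence of colourings for which each pair $(T,\ell)$ eventually fails. Let $c$ be their ultralimit. It suffices to find a standard pair and standard towers and joinings that work for $c$, with strict inequalities.

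\subsection{Background}

All Lie groups below are standard, connected, simply connected and nilpotent, with a rational structure given by a lattice. The lattice of $G$ is $G_\Z$. A map $g$ is \emph{polynomial} if $\log g$ is a polynomial of standard degree with hyperreal coefficients. A \emph{nilfunction} is a function $F(g(z)G_\Z)$ with $F$ standard and continuous. We use three facts.

\begin{itemize}
\item[(F1)] A bounded internal function on $[0,1]^d$ whose Gowers $U^{k+1}(\R^d)$ norm is not infinitesimal has non-infinitesimal correlation with a nilfunction.
\item[(F2)] Let $g$ be polynomial and let $Q$ be a cube of standard side. Suppose that $\xi(\log g)$ has unbounded oscillation on $Q$, for every non-zero rational functional $\xi$ on $\mathfrak g$ that vanishes on $[\mathfrak g,\mathfrak g]$. Then $gG_\Z$ is equidistributed on $Q$.
\item[(F3)] The integral over a cube of $\phi(x,y_n)\prod_{m\neq n}f_m(z_m)$, with bounded factors, is infinitesimal if some $f_m$ has infinitesimal $U^{k+1}$ norm.
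\end{itemize}

Fact (F2) is the multiparameter theorem of \cite[Section 8]{GT}, with equal side lengths, applied on a sufficiently fine grid in $Q$. Fact (F3) is the generalised von Neumann inequality. One applies Cauchy--Schwarz once for each other index $l$, along the translations that fix $(x,y_l)$. These move $z_m$, since $\theta_m\neq\theta_l$.

Fact (F1) is the inverse theorem of \cite{GTZ}, transferred to $\R^d$ as follows. Approximate the function in $L^1$ by one that is constant on cubes of side $1/n$, for a hyperinteger $n$. The Gowers--Cauchy--Schwarz inequality and a Freiman embedding into $\Z$ allow us to apply \cite{GTZ}. This gives correlation with some $F(g(\lfloor nz\rfloor)G_\Z)$.

To remove the integer part, take the group of polynomial maps $\R^d\to G$ adapted to the filtration of $g$. Form its semidirect product with $\R^d$, acting by translations $\tau_t$. This is nilpotent, with a lattice generated by $\Z^d$ and the maps sending $\Z^d$ into $G_\Z$. Every point of the quotient has the form $h\tau_b$ with $b\in[0,1)^d$. If $\varphi$ is a bump function inside $(0,1)^d$, then $\varphi(b)F(h(-b)G_\Z)$ is well defined and continuous. Its value at $\tau_{nz}g$ is $\varphi(\{nz\})F(g(\lfloor nz\rfloor)G_\Z)$, and (F1) follows.

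\subsection{Proof of Proposition \ref{struct}}

\textsc{Part 1: regularisation.} Let $\mathbb K=\Q(r_1,\ldots,r_k,\theta_0,\ldots,\theta_k)$. The bounded hyperreals $O$ form a $\mathbb K$-subspace of ${}^*\R$. Choose a complementary subspace $\mathbb W$.

Up to a lattice element on the right, every polynomial map factors as $bg$, where $\log b$ has coefficients in $O$, while $\log g$ has coefficients in $\mathbb W$ and no constant term. (Coordinates refer to a rational basis.) To see this, first make the value at $0$ bounded. Then descend the lower central series, at each level splitting the remaining error according to $O\oplus\mathbb W$.

Let $\mathcal Z$ be the $\sigma$-field generated by the nilfunctions on the Loeb space of $[0,1]^d$. Let $F^\infty$ be the conditional law of $c$ given $\mathcal Z$. Approximate it in $L^1$ by a nilfunction with values in the strictly positive probability vectors, and factor the polynomial map. The factor $b$ is nearly constant on small cubes. So, for some standard $\ell\leq\delta$, $F^\infty$ is within $\delta/2$ in $L^1$ of a function $F(z)$ which equals $F_I(g(z)G_\Z)$ on each dyadic cube $I$ of side $\ell$. Here each $F_I$ is continuous and strictly positive.

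Recolour $z$ at random. Keep its colour $c$ with probability $\min(1,F_c/F_c^\infty)$, and otherwise choose a colour with probability proportional to $(F-F^\infty)_+$. Let $f(z)$ be an internal lifting of the law of the new colour. Then $\E[f|\mathcal Z]=F$, so $f-F$ has infinitesimal Gowers norm by (F1). The mean probability of a change is less than $\delta$, which will give (S1).

Below, $\lambda$ ranges over the $\Q$-linear maps $\mathbb W\to\Q$. We say that a polynomial with coefficients in $\mathfrak g_\Q\otimes\mathbb W$ \emph{generates} the Lie algebra generated by the images of its coefficients under all $\lambda$. This algebra is rational. Non-zero elements of $\mathbb W$ are unbounded, so by (F2) such a polynomial without constant term equidistributes, on every cube of standard side, in the corresponding subnilmanifold.

We may assume that $\log g$ generates $\mathfrak g$. Put
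\[\mathbf g(v)=\big(g(z_1(v)),\ldots,g(z_k(v))\big).\]
Then $\log\mathbf g$ also has coefficients in $\mathbb W$. Let it generate $\mathfrak h\subseteq\mathfrak g^k$, with group $H$ and nilmanifold $Y$. The monomials in $x$ alone show that $H$ contains the diagonal copy of $G$.

\textsc{Part 2: the filtrations.} Order $\Z^k\times\Z^{k+1}$ lexicographically, with unit vectors $\e_0',\ldots,\e_k'$ in the second factor. Give $r_n$ degree $-(\e_n,0)$ and $\theta_n$ degree $-(0,\e_n')$. A polynomial in these numbers has the largest degree of its monomials. By algebraic independence this defines a degree on $\mathbb K$, additive under products. Extend it to $\mathbb W$ by fixing a $\mathbb K$-basis and taking the largest degree of a coordinate.

Let $\mathcal L_{s,i}$ be the set of $\lambda$ that vanish on all elements of degree at most $(s,i)$. We allow $i=\pm\infty$. Composition with multiplication by $r_n$ maps $\mathcal L_{s,i}$ onto $\mathcal L_{s+\e_n,i}$. For $\theta_n$, it maps $\mathcal L_{s,i}$ onto $\mathcal L_{s,i+\e_n'}$. In particular, $\mathcal L_{s,\pm\infty}$ is invariant under $\Q(\theta_0,\ldots,\theta_k)$.

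Let $\mathfrak n_s$ be the ideal of $\mathfrak g$ generated by the images of the coefficients of $\log g$ under $\mathcal L_{s,\infty}$. Define $\mathfrak n_{s-}$ using $\mathcal L_{s,-\infty}$. Only finitely many degrees occur in a finite-dimensional $\Q$-subspace of $\mathbb W$. So these ideals decrease from $\mathfrak g$ to $0$ through finitely many jumps, at most $T=1+\dim G$ of them.

The tower $X_I$ is $G/G_\Z$ together with a colour of conditional law $F_I$. The $\sigma$-field $\mathcal X_s$ consists of the $\exp\mathfrak n_s$-invariant subsets of $G/G_\Z$.

Let $\partial_1,\partial_2$ be the gradients in $u_1,u_2$, and put $\partial^{(n)}=\partial_2-\theta_n\partial_1$. For any of these operators $\partial$, let $\mathfrak i(\partial;s,i)$ be the ideal of $\mathfrak h$ generated by the images of the coefficients of $\partial\log\mathbf g$ under $\mathcal L_{s,i}$. Let $\mathfrak h^{(n)}$ be the corresponding ideal for $\partial^{(n)}$ with $\lambda$ unrestricted. By the invariance just noted, for $n\neq m$,
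\begin{equation}\label{split}
\mathfrak h_s:=\mathfrak i(\partial_1;s,\infty)+\mathfrak i(\partial_2;s,\infty)=\mathfrak i(\partial^{(n)};s,\infty)+\mathfrak i(\partial^{(m)};s,\infty).
\end{equation}
The same holds for $\mathfrak h_{s-}$, defined using $-\infty$.

Let $\Omega$ be $Y$ together with $k$ conditionally independent colours, with laws $F_{I_n}$ evaluated at the coordinates. Let $\F_s$ consist of the $\exp\mathfrak h_s$-invariant subsets of $Y$. Let $\A_n$ be generated by the $\exp\mathfrak h^{(n)}$-invariant subsets and, if $n\geq1$, the $n$th colour.

\textsc{Part 3: this is a joining.} Conditional expectations associated with rational ideals are averages over orbits of normal subgroups. They commute, and their product is the average associated with the sum of the ideals. This gives (J2), and (J4) is immediate.

The $n$th coordinate of $\partial^{(n)}\log\mathbf g$ is zero, so $\pi_n$ is $\A_n$-measurable. The $n$th coordinate of $\partial_1\log\mathbf g$ is $r_n(\nabla\log g)(z_n)$. Its coefficients are $r_n\Q[r_n,\theta_n]$-multiples of those of $\log g$. The monomials in $x$ alone give a non-zero integer multiple of $r_n$ times each coefficient of $\log g$. Since $r_n$ has negative degree, $\mathfrak h_s$ projects onto exactly $\mathfrak n_{s+\e_n}$, and likewise at $s-$. This is (J1).

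Averaging along $\mathfrak i(\partial^{(n)};s,-\infty)$ fixes an $\A_n\cap\F_s$-measurable function. By \eqref{split}, it replaces an $\A_m\cap\F_s$-measurable function by its conditional expectation on $\F_{s-}$. So these $\sigma$-fields are pairwise independent given $\F_{s-}$.

For \eqref{ros}, let $\phi_n$ be $\A_n\cap\F_s$-measurable and conditionally centred. The ideals $\mathfrak i(\partial_1;s,i)$ and $\mathfrak i(\partial_2;s,i)$ define two commuting finite filtrations indexed by $i$, with martingale difference operators $\Delta^1_i$ and $\Delta^2_i$. Modulo $\mathfrak h^{(n)}$ we have
\[\mathfrak i(\partial_2;s,i)=\mathfrak i(\partial_1;s,i+\e_n').\]
Hence $\phi_n=\sum_{i',i}\Delta^1_{i'}\Delta^2_i\phi_n$, and a term vanishes unless $i'=i+\e_n'$. In particular, each pair $(i',i)$ is used by at most one $n$.

Let $S_n$ be the square function of this expansion of $\phi_n$. Burkholder's inequality for martingale transforms \cite{Bu}, applied in each filtration, and Khintchine's inequality show that the $L^4$ norm of such an expansion is comparable with that of its square function. Each $S_n$ is $\A_n\cap\F_s$-measurable. So, conditionally on $\F_{s-}$,
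\[\E\Big(\sum\phi_n\Big)^4\ls\E\Big(\sum S_n^2\Big)^2\ls\sum\E\phi_n^4+\Big(\sum\E\phi_n^2\Big)^2.\]
This proves (J3).

\textsc{Part 4: the coupling.} Let $h\in G$ be random, with a standard smooth density supported very near the identity. Let $\mathcal K_z$ be the law of $hg(z)G_\Z$ together with an independent colour of law $f(z)$. Let $h'\in H$ have a standard smooth density of much smaller support. Given $v$, let $\omega$ consist of the image in $Y$ of $(h,\ldots,h)h'\mathbf g(v)$, and independent colours with laws $f(z_n)$. Then the law of $\pi_n\omega$ given $v$ is as close as we wish to $\mathcal K_{z_n}$.

Let $D$ be a function on $\Omega$ with $|D|\leq1$, and let $\phi$ be as in (S3). Averaging over $h$ and $h'$ puts $D$ in a fixed compact set of continuous functions. So it can be approximated, uniformly in $D$, by sums of products of continuous functions of the $k$ coordinates. By (F3), in $\E[D(\omega)\phi]$ we may then replace $f(z_m)$ by $F(z_m)$ for every $m\neq n$.

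Taking $n=0$ and $\phi=1$, equidistribution shows that the law of $\omega$ is as close as we wish to that of $\Omega$. The same argument for a single point gives (S2).

Now suppose that $\E[D|\A_n]=0$. After the replacement, and up to an arbitrarily small error from the continuity of the $F_I$, we are left with one integral for each value of the $n$th colour. It has the form $\int_QD'(\mathbf g(v))\phi'(x,y_n)\,dv$, where $|\phi'|\leq1$ and $D'$ ranges over a compact set of continuous functions with zero average along $\mathfrak h^{(n)}$. By Cauchy--Schwarz it suffices to show that
\[\int D'(\mathbf g(v))\,D'\big(\mathbf g(v+(0,-\theta_nt,t))\big)\,dv\,dt\]
is infinitesimal, over the convex region where both arguments lie in $Q$. The pair of polynomials here generates a subalgebra of $\mathfrak h\times\mathfrak h$. The terms constant in $t$ show that it contains the diagonal, and the terms linear in $t$ then show that it contains $0\times\mathfrak h^{(n)}$. So the integral is infinitesimal by equidistribution.

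Finally, modify $\omega$ on an event of small probability so that it has exactly the law of $\Omega$. Then (S3) follows by duality. \qed

\section{Proof of Theorems \ref{main}, \ref{param} and Corollary \ref{linecor}}\label{finalsec}

Constants may now depend on $d$ and $\mathcal U$. Fix a small $\eps>0$. We will show, for every $N$ and every finite union $E\subseteq[0,1)^d$ of dyadic cubes with $|E|>1-\eps$, that some $v\in[0,1]^d\times\mathcal U$ has $z_1,\ldots,z_N\in E$.

There are $N$ stages. Stage $k$ steers $z_1,\ldots,z_k$. The next point $z_{k+1}$ plays the role of the index $0$, with $\theta_0=\theta_{k+1}$.

\subsection{Choice of the sequence}

Take $r_1$ much smaller than $\eps$. Suppose that $r_1,\ldots,r_k$ have been chosen. We call a quantity \emph{$k$-small} if the choices below make it smaller than any prescribed positive function of $\eps$, $k$, $r_1,\ldots,r_k$ and the parameters of the earlier stages, uniformly in $E$ and $N$. Thus $k$-small errors sum to $O(\eps)$, even after multiplication by bounds from earlier stages.

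Choose a $k$-small $\eta$ and put $M=U(\eta)+1$. Given a threshold $t>0$, choose the following in order, each sufficiently small in terms of everything before it:
\begin{itemize}
\item a rounding mesh, which bounds the number $q$ of colours used below;
\item a number $\delta$;
\item a function $\chi$, with $\chi(T)$ small also in terms of $T$;
\item a new threshold $t^+$, small also in terms of the whole list given by Proposition \ref{struct}.
\end{itemize}
Start from $t_1$ small in terms of $\eta$, and put $t_{i+1}=t_i^+$ for $i\leq\lceil M^2/\eta^2\rceil$. This gives finitely many possible sets of parameters for stage $k$. Choose $r_{k+1}$ sufficiently small in terms of all of them. We always keep the $r_n$ and $\theta_n$ jointly algebraically independent.

\subsection{Predictions}

We construct, backwards in $k$, functions $\Phi_k$ and vectors $p_k$ that are constant on dyadic cubes of side $\ell_k$, with
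\begin{equation}\label{Lb}
L(p_k)\leq U(\Phi_k)+2^{-k},\qquad p_k=0\text{ where }\Phi_k=0.
\end{equation}
Begin with $\Phi_{N+1}=\1_E$ and $p_{N+1}=0$, and with $\ell_{N+1},\chi_{N+1}$ sufficiently small. Let $\D_k$ be the $\sigma$-field of dyadic cubes of side $\chi_k^2\ell_k$. Let $\iota_k$ be the uniform law on the centred cube of side $\chi_k\ell_k$ in $\R^d$.

Suppose that $\Phi_{k+1},p_{k+1}$ are given. The \emph{mean} of a label $l$ is $\int p_{k+1}(z;l)\1\{\Phi_{k+1}\geq\eta\}\,dz$. The means total at most $M$. Choose $i$ such that the means in $(t_{i+1},t_i]$ total at most $\eta^2/M$, and use the parameters belonging to $t_i$. Call these labels \emph{intermediate}, those of larger mean \emph{tracked}, and the rest \emph{light}.

Give $z$ the colour $*$ if $\Phi_{k+1}(z)<\eta$, or if the intermediate entries of $p_{k+1}(z)$ total more than $\eta/M$. The second event has measure at most $\eta$ outside the first. Otherwise, let the colour record $\Phi_{k+1}(z)$ rounded down and the tracked entries of $p_{k+1}(z)$ rounded up.

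Apply Proposition \ref{struct}, obtaining $\ell_k$ and $\chi_k$. On each tower, read $\Phi_\en$ and $p_\en$ from the colour, with both zero for $*$. On a cube $I$ whose tower has $\Phi_\st\geq\eta$, put
\[\Phi_k=\Phi_\st,\qquad p_k=p_\st,\qquad W_k^0(z)=\int W\,\1\{\text{colour}=c(z)\}\,d\mathcal K_z.\]
On the other cubes set all three to zero. Lemma \ref{one}(a) gives \eqref{Lb}, and $\int\Phi_k\geq\int\Phi_{k+1}$ up to a $k$-small error. Define
\[W_k=(1+\delta)^{-1}\1\{c\neq*\}\,\E[W_k^0*\iota_{k+1}|\D_{k+1}].\]
This is bounded in terms of the parameters of stage $k$, and $\E[W_k|\D_k]\leq1$ by (S2).

By Lemma \ref{one}(b), $\E[W\log W]\leq M$. So $W$ is uniformly integrable, with a bound that does not depend on $T$. By (S1), mismatched colours therefore carry mass $O(M/\log(1/\delta))$. Also, a shift with law $\iota_{k+1}$ changes the colour only on a $(k+1)$-small set. Hence, for any scalar or $\ell^1$-valued function $F$ of the colour which is bounded in terms of $\eta$,
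\begin{equation}\label{match}
\E[W_kF(c)|\D_k]-\1\{\Phi_k>0\}\,\E^*F\quad\text{is $k$-small in }L^1.
\end{equation}
Here $\E^*$ refers to the tower of the cube containing the point.

We also need an exact version of the predictions. Set $P_{N+1}=0$ and
\[P_k=p_k^{\rm new}+\E[W_kP_{k+1}|\D_k].\]
By backward induction,
\begin{equation}\label{close}
\sup_l\int|P_k(l)-p_k(l)|\quad\text{and}\quad\sum_{l\text{ tracked}}\int|P_k(l)-p_k(l)|\quad\text{are $k$-small.}
\end{equation}
Indeed, replacing $P_{k+1}$ by $p_{k+1}$ costs a $(k+1)$-small error. For tracked labels we then use \eqref{match}. Any other old label has mean at most $t_1$ and is bounded by $M$ where $W_k>0$, so uniform integrability applies.

Let $W_0$ be the indicator of the $\D_1$-cubes that have $\Phi_1\geq1-\sqrt\eps$ and lie at distance at least $\eps$ from the boundary of $[0,1]^d$. Then $\int W_0=1-O(\sqrt\eps)$. Write $W_{n,k}=W_n\cdots W_{k-1}$, and define
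\[S_k=\big\{W_{0,i}\geq1/2\text{ and }W_{0,i}\|P_i\|\leq1\text{ for }1\leq i\leq k\big\},\qquad f_k=\1_{S_k}W_{0,k}P_k.\]
Each entry of $(f_k)$ is a non-negative $(\D_k)$-supermartingale, and $\|f_k\|\leq1$.

\begin{lemma}\label{mass}
We have $\int W_0\|P_1\|\ls\sqrt\eps$ and $1-|S_{N+1}|\ls\sqrt\eps$.
\end{lemma}
\begin{proof}
Let $U_k=\int W_{0,k}U(\Phi_k)$. By Lemma \ref{one}(c), \eqref{match} and \eqref{close}, up to a $k$-small error,
\[\int W_{0,k}\|p_k^{\rm new}\|\leq U_k-U_{k+1}+\frac13\sum_{l\text{ tracked}}\int\big(W_{0,k}\psi(P_k(l))-W_{0,k+1}\psi(P_{k+1}(l))\big).\]
By Jensen's inequality the last integral is non-negative for every label, so we may extend the sum to all labels. Summing over $k$ gives
\[\int W_0\|P_1\|\leq U_1+\frac13\int W_0\|P_1\|+O(\eps).\]
As $U_1\ls\sqrt\eps$, the first claim follows. By the maximal inequality, $W_{0,k}\|P_k\|$ ever exceeds $1$ only on a set of measure $O(\sqrt\eps)$.

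By Lemma \ref{one}(b), (S1), (S2) and concavity of the square root, $\int\sqrt{W_{0,k}}\,e^{-U(\Phi_k)}$ is non-decreasing in $k$, up to $k$-small errors. So $\int\sqrt{W_{0,N+1}}\geq1-O(\sqrt\eps)$. Stop the supermartingale $W_{0,k}$ when it first falls below $1/2$. The identity $2\sqrt w=1+w-(1-\sqrt w)^2$ shows that this happens on a set of measure $O(\sqrt\eps)$.
\end{proof}

\subsection{The number of collisions}

The next lemma is where we use that the differences $\e_n-\e_m$ are distinct. It allows an arbitrary dependence between a new point and $x$ during the stage in which they separate.

\begin{lemma}\label{carl}
Let $\varpi_n$ be probability measures on pairs $(x,z)$, both of whose marginals are within $O(\eps2^{-n})$ of Lebesgue measure on $[0,1]^d$. For $n\geq2$, suppose that $x$ and $z$ lie in the same $\D_{n-1}$-cube with $\varpi_n$-probability $1-O(\eps2^{-n})$. Then
\[\sum_{n<m\leq N+1}\int\sum_sf_n(z;s+\e_n)f_n(x;s+\e_m)\,d\varpi_n\ls\sqrt\eps.\]
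\end{lemma}
\begin{proof}
Regard the labels of each stage as points of $\Z^{N+1}$. Define a kernel $K_n$ which vanishes between different stages, and otherwise equals
\[K_n(l,l')=\prod_{i\leq n}2^{-|l_i-l_i'|}\prod_{i>n}4^{-|l_i-l_i'|}.\]
The Fourier transforms of the factors are Poisson kernels. Hence $0\leq K_{n-1}\leq5K_n$ as quadratic forms. The kernel $B_n=K_n-K_{n-1}$ has entries in $[0,1]$, and equals $1/16$ when $l-l'=\e_n-\e_m$ with $m>n$. So it suffices to sum $\int\langle f_n(z),B_nf_n(x)\rangle\,d\varpi_n$.

The term $n=1$ is at most $\E\|f_1\|+O(\eps)$. For $n\geq2$, write $f_n=g+h$ with $g=\E[f_n|\D_{n-1}]$. Up to $O(\eps2^{-n})$ the cross terms vanish, and the $n$th term is at most
\[\E\langle g,B_ng\rangle+6\,\E\langle h,K_nh\rangle.\]
Let $A_n=\E\langle f_n,K_nf_n\rangle\leq\E\|f_1\|$. Since $0\leq g\leq f_{n-1}$ and $\|f_{n-1}\|\leq1$,
\[\E\langle g,B_ng\rangle+\E\langle h,K_nh\rangle=A_n-\E\langle g,K_{n-1}g\rangle\leq A_n-A_{n-1}+2\,\E\big(\|f_{n-1}\|-\|f_n\|\big).\]
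Sum over $n$ and apply Lemma \ref{mass}.
\end{proof}

\subsection{Adding the points}

We construct sub-probability measures $\mu_k$ on states $(v,R_1,\ldots,R_k)$, with $R_n\in[1/2,2]$, and probability densities $\varpi_n$ as in Lemma \ref{carl}, such that:
\begin{itemize}
\item[(M1)] The law of $v$ has a density bounded in terms of the stages before $k$. The law of $x$ has density at most $\1_{S_k}$.
\item[(M2)] For $n\leq k$, the law of $(x,z_n)$ under $R_n\mu_k$ has density at most $\varpi_n(x,z)\1_{S_n}(z)W_{n,k}(z)$.
\item[(M3)] $\varpi_n$ is bounded and Lipschitz, in terms of $r_n$ and the stages before $n$.
\end{itemize}
By (M2), $\Phi_k(z_n)>0$ almost everywhere for $n\leq k$. Let $\Psi_k$ be the potential \eqref{pot} formed from the vectors $p_k(z_n)$, with $p_0=0$. Define the cost
\[\mathcal C_k=\beta\Big(1-\int d\mu_k\Big)+\int\Psi_k\,d\mu_k.\]
Discarding mass $m$ increases the cost by at most $\beta m$. In particular, if one of the density bounds fails by a $k$-small amount in $L^1$, we can restore it at $k$-small cost.

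For $\mu_1$, take $x$ uniform on $[0,1]^d$ plus a uniform shift of size $\eps/10$, and take $(u_1,u_2)$ uniform on the middle half of $\mathcal U$. Let $\varpi_1$ be the law of $(x,z_1)$. Set $R_1=1$ and restrict to $x,z_1\in S_1$. Then $\mathcal C_1\ls\sqrt\eps$. All later displacements will be so small that $v$ stays in $[0,1]^d\times\mathcal U$, and each $z_n$ stays in $[0,1)^d$.

\textsc{The transition.} Given a state, let $Q=v+[0,\chi_k^3\ell_k]^{3d}$. Discard the $k$-small mass for which some $z_n(Q)$ meets two cubes of side $\ell_k$. Let $(v',\omega)$ be the coupling in (S3). Put
\[\phi(v';s)=2(f_{k+1}*\iota_{k+1})\big(z_{k+1}(v');s+\e_{k+1}\big),\]
for those $s$ such that some $s+\e_n$, $n\leq k$, is tracked. This is a function of $(x,y_{k+1})$.

Apply Proposition \ref{game} to the conditional expectation on $\A_0$ of $\E[\phi|\omega]$. Weight the coupling by the resulting $D(\omega)$, and move to $(v',R')$. Discard the states in which the colour of some $\pi_n\omega$ differs from $c(z_n(v'))$.

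Next shift $x$ by an independent variable of law $\iota_{k+1}$. Discard the $(k+1)$-small mass for which some $z_n$, $n\leq k$, changes its cube of side $\ell_{k+1}$. Finally set $R_{k+1}=1$ and restrict to $x,z_{k+1}\in S_{k+1}$. These constructions are measurable in the state.

\textsc{The marginals.} The bound in (M2) is a Lipschitz function times a bounded $\D_k$-measurable function. So it changes negligibly in $L^1$ under displacements within $Q$. By \eqref{gm} and (S3), applied to each colour separately, the weighted move multiplies it by $W_k^0(z)$. The shift replaces $W_k^0$ by $W_k$. All errors are $k$-small, so (M2) can be restored for $n\leq k$.

By \eqref{gm} and (S3) again, the new law of $(x,y_{k+1})$ is dominated, up to a $k$-small error, by the law obtained with $D=1$. To define $\varpi_{k+1}$, enlarge the $\mu_k$-law of $(x,y_{k+1})$ to a probability measure with $x$ uniform. Apply the move with $D=1$ and then the shift, and take the law of $(x,z_{k+1})$. Averaging over $Q$ gives (M3). Since $r_{k+1}$ is much smaller than the side of $Q$, the hypotheses of Lemma \ref{carl} hold.

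For the same reason, before the last restriction both $x$ and $z_{k+1}$ have density at most $\1_{S_k}$, up to $k$-small errors. So that restriction loses mass at most $2|S_k\setminus S_{k+1}|$ plus a $k$-small amount. This establishes (M1)--(M3) for $\mu_{k+1}$.

\textsc{The final potential.} We claim that $\int\Psi_{k+1}\,d\mu_{k+1}$ exceeds $\int\E[D\Psi_\en]\,d\mu_k$ by at most a $k$-small amount. For $n\leq k$, the vector $p_{k+1}(z_n)$ has norm at most $M$, and its tracked entries were rounded up. Under Lebesgue measure on $v$, each pair $(z_n,z_m)$ with $n<m\leq k+1$ has a density bounded in terms of $r_1,\ldots,r_k$.

First replace $p_{k+1}(z_{k+1})$ by $P_{k+1}(z_{k+1})\leq2f_{k+1}(z_{k+1})$. By \eqref{close} and the bounded densities, the error is $(k+1)$-small. The intermediate entries of the points $n\leq k$ then contribute $O(k^2\eta)$. Their light entries contribute at most $t_{i+1}$ times a quantity bounded before $t_{i+1}$ was chosen. The remaining terms are bounded by those of $\Psi_\en$, using Jensen's inequality and (S3) for the new point. This proves the claim.

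\textsc{The right side of \eqref{gc}.} Up to a $k$-small error in $\ell^1$, $\E\phi$ is the relevant part of an average of $2f_{k+1}$ over translates of $x$. These translations are much smaller than a $\D_k$-cube. The Jensen gaps in \eqref{gc} are non-negative. So, by (M1) and concavity, their integral is at most
\[\Delta_k=\int\sum_l\big(\psi(2f_k(l))-\psi(2f_{k+1}(l))\big)\]
plus a $k$-small error. The sum of the $\Delta_k$ telescopes, and is at most $2\int\|f_1\|\ls\sqrt\eps$.

Also
\[\Psi_\st\leq\Psi_k+2\sum_{n\leq k}R_n\sum_sp_k(z_n;s+\e_n)\,\E\phi(s).\]
By (M3), there is a $\D_n\otimes\D_n$-measurable function $\hat\varpi_n$ which dominates all translates of $\varpi_n$ by less than one $\D_n$-cube, and exceeds $\varpi_n$ by an $n$-small amount. Now use (M2), \eqref{close} and $\1_{S_n}W_{n,k}\leq2\1_{S_n}W_{0,k}$. Up to a $k$-small error, the $n$th term integrates to at most a constant times
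\[\iint\hat\varpi_n(x,z)\sum_s(\1_{S_n}W_{0,k}P_k)(z;s+\e_n)\,f_{k+1}(x;s+\e_{k+1})\,dx\,dz.\]
By the supermartingale property in each variable, this is at most
\[I_{n,k}=\iint\hat\varpi_n(x,z)\sum_sf_n(z;s+\e_n)f_n(x;s+\e_{k+1})\,dx\,dz.\]
For fixed $n$, the sums over $s$ total at most $\|f_n(z)\|\|f_n(x)\|\leq1$ as $k$ varies. So replacing $\hat\varpi_n$ by $\varpi_n$ costs only an $n$-small error in total. Lemma \ref{carl} gives $\sum_{n\leq k\leq N}I_{n,k}\ls\sqrt\eps$.

\subsection{Completion of the proofs}

Collecting the estimates above,
\[\mathcal C_{N+1}\ls\mathcal C_1+\sum_{n\leq k\leq N}I_{n,k}+\sum_{k\leq N}\big(\Delta_k+|S_k\setminus S_{k+1}|\big)+\eps\ls\sqrt\eps.\]
The constant does not depend on $E$, $N$ or $\eps$. For small $\eps$ we get $\mathcal C_{N+1}<\beta$, so $\mu_{N+1}\neq0$. Since $\Phi_{N+1}=\1_E$, some $v\in[0,1]^d\times\mathcal U$ has $z_1,\ldots,z_N\in E$.

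Now let $E\subseteq[0,1]^d$ be compact, with $|E|>1-\eps$. For each $N$, apply this to the union of the dyadic cubes of side $2^{-N}$ in $[0,1)^d$ that meet $E$. Any limit point $v$ of the resulting parameters has $z_n(v)\in E$ for all $n$. This proves Theorem \ref{param}. \qed

\medskip
By the Lebesgue density theorem, every set of positive measure contains an image, under a translation and a positive dilation, of a compact set as in Theorem \ref{param}.

For Theorem \ref{main}, choose $\mathcal U$ so that $u_1$ and $u_2$ are linearly independent throughout it, and let
\[A=\{0\}\cup\{r_n(\e_1+\theta_n\e_2):n\geq1\}\subseteq\R^d.\]
The assignment $\e_1\mapsto u_1$, $\e_2\mapsto u_2$ extends to an invertible linear map $M$. The compact set contains each $z_n$, and hence their limit $x$. So it contains $x+MA$. \qed

\medskip
For Corollary \ref{linecor}, take $d=1$, $\mathcal U=[1,2]^2$, $a_n=r_n$ and $b_n=r_n\theta_n$. \qed

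\end{document}
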